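\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,dsfont}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{oss}{Remark}
\newtheorem{defi}{Definition}
\DeclareMathOperator{\tv}{\mathbb V}
\DeclareMathOperator{\rk}{rk}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\done}{\hfill$\square$}

\title{Strong Coordination over Noisy Channels:\\
the Rate of Common Randomness Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two nodes joined by a discrete memoryless channel wish to strongly coordinate an action with a source, that is, to simulate one channel with another. When common randomness is unlimited, capacity decides whether this is possible. We prove that the least sufficient rate of common randomness cannot be computed, even to within an arbitrary additive constant. The same holds for the rate at which one channel can be converted into another without common randomness, and for the rate at which one pair of correlated sources can be converted into another without communication. None of these quantities has a computable single-letter or finite-letter formula. The proof maps a Turing machine to two finite channels. If the machine halts, the first simulates the second exactly. If not, approximate simulation fails even with extra channel uses and common randomness of small positive rate.
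\end{abstract}

\section{Introduction}
Coordination theory asks which joint behaviors separate agents can produce with limited communication \cite{cpc}. In its basic noisy instance, one node observes a source, a second node must choose an action, and a discrete memoryless channel joins them. If only the joint histogram of source and action matters (\emph{empirical coordination}), it suffices to compare a mutual information with the capacity. The same comparison settles \emph{strong coordination}, where the two sequences must be close to i.i.d.\ in total variation, provided that common randomness is free \cite{bsst,cuff}. What remains to be found is how much common randomness is needed.

Cuff determined this rate for a noiseless link \cite{cuff}. For noisy channels, Haddadpour \emph{et al.} gave an inner bound based on hybrid coding, and an outer bound \cite{hadd}. Further schemes appear in \cite{obead}. Cervia, Luzzi, Le Treust and Bloch, whose work is our starting point, extended the hybrid scheme so that the channel signals are coordinated too \cite{cervia,cervia2}. Outside special cases, the bounds in these works are not known to meet. Berg \emph{et al.} studied the companion problem in which the nodes hold correlated sources and cannot communicate \cite{berg}. They conjectured that symbol-by-symbol processing is optimal when the sources have no common part.

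We show that already for the coordination of source and action, no computable inner and outer bounds can meet in general. No algorithm can tell whether the required rate of common randomness is zero or exceeds any prescribed number. The same construction shows that the conversion rates between two channels, and between two correlated sources, are uncomputable, and it disproves the conjecture of \cite{berg}. In contrast, with free common randomness the conversion rate is capacity divided by the mutual information of the target. Likewise, simulating a \emph{single} sample from unlimited copies of a source is decidable up to any approximation gap \cite{gks,dmn}.

Earlier undecidability results in Shannon theory include those for channels with memory \cite{elkouss} and for network coding and entropy regions with an unbounded number of variables \cite{li,ky}. Our setting has two nodes and no memory. We reduce from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick \cite{bclv,bcv}, whose undecidability builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{mip}. The main step is to show that, for suitable channels, every good code essentially permutes pieces of the source, although the channel has capacity to spare. Two known ideas enter this step. One is the Friedgut--Kalai--Naor theorem \cite{fkn}, which was used in \cite{berg} to prove a rigidity result for two nearly equal binary symmetric sources. The other is that the mutual information between a line and a point on it cannot be extracted \cite{cmrsv}.

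Section~\ref{sec:prel} collects the tools, and Section~\ref{sec:model} gives the model and the results. Section~\ref{sec:ach} constructs the channels and treats halting machines. Section~\ref{sec:conv} proves the converse. Two lemmas and the corollaries are proved in the Appendix.

\section{Preliminaries}\label{sec:prel}
All alphabets are finite and logarithms are binary. We write $[a,b]$ for $\{a,\dots,b\}$, $\tv$ for total variation distance, and $M_A$ for the subvector of $M$ indexed by a set $A$.

A \emph{test} consists of a nontrivial finitely generated free group with identity $e$, a ball $\cA$ of radius at least one around $e$ in the word metric, and a family $\cD$ of subsets of $\cA$. If $\sigma$ is an action of the group on a finite nonempty set, a point $v$ \emph{passes} when $\{a\in\cA:\sigma(a)v=v\}\in\cD$.

\begin{lem}[\cite{bclv,bcv}]\label{lem:test}
There is an algorithm that maps a Turing machine $\cM$ to a test and a rational $\lambda>0$ with the following properties. If $\cM$ halts, there is a finite action in which every point passes. If $\cM$ does not halt, then in every finite action at least a fraction $\lambda$ of the points fail.
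\end{lem}

This is \cite[Theorem 1.1]{bcv} composed with the second main theorem of \cite{bclv}, which converts tailored games into subgroup tests with perfect completeness and an explicit loss in soundness. A subgroup test is defined there as a distribution over finitely many predicates of the stabilizer of $v$. To obtain the form above, let $\cA$ contain all words that these predicates inspect, and let $\cD$ be their conjunction.

The next lemma is a large-alphabet variant of the theorem of \cite{fkn}. We give a direct proof in the Appendix.

\begin{lem}\label{lem:dict}
Let $\kappa$ be a function of independent random variables $J_0,\dots,J_N$, with $N\ge1$. For $A\subseteq[0,N]$, let $p(A)$ be the probability that $\kappa$ keeps its value when the variables outside $A$ are redrawn independently. Put
\[
\delta=2+3p(\emptyset)-4\cdot2^{-N}\sum_{A\subseteq[1,N]}p(A).
\]
Then $\delta\ge0$, and some $j\in[1,N]$ satisfies $|p(A)-\mathds 1\{j\in A\}|\le22\sqrt\delta$ for all $A\subseteq[0,N]$.
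\end{lem}

\begin{oss}\label{oss:facts}
We use two standard facts. First, if two distributions on a set of size $2^{O(n)}$ are at distance $o(1)$, their entropies differ by $o(n)$ \cite[Lemma 2.7]{ck}. Second, since $I(G;B|T)\le I(A;B|T)+H(G|A)$, any four random variables satisfy
\begin{equation}\label{eq:common}
H(G|T)\le H(G|A)+H(G|B)+I(A;B|T).
\end{equation}
\end{oss}

\section{System model and main result}\label{sec:model}
We are given a channel $W=\bar P_{Y|X}$ and a target $\bar P_{S\widehat S}=\bar P_SV$, where $V$ is a second channel. In an $(n,m,R_0)$ \emph{code}, the nodes share a uniform variable $C\in[1,\lfloor2^{nR_0}\rfloor]$, independent of the i.i.d.\ source $S^n$. The encoder draws $X^m$ from $(S^n,C)$ and sends it through $W^{\otimes m}$. The decoder draws $\widehat S^n$ from $(Y^m,C)$. Private randomness is free. The \emph{error} of the code is $\tv(P_{S^n\widehat S^n},\bar P_{S\widehat S}^{\otimes n})$.

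\begin{defi}
The \emph{rate of common randomness} $R_0^*$ is the infimum of the $R_0$ for which there are $(n,n,R_0)$ codes with error tending to zero. The \emph{channel conversion rate} $\alpha^*$ is the supremum of the $\alpha$ for which there are $(n,\lceil n/\alpha\rceil,0)$ codes with error tending to zero. The \emph{source conversion rate} $\alpha^*_{\rm s}$ is defined like $\alpha^*$, except that $(X^m,Y^m)$ is i.i.d.\ with a given law $\bar P_{XY}$, the first node draws $S^n$ from $X^m$, and the second draws $\widehat S^n$ from $Y^m$.
\end{defi}

\begin{teo}\label{teo:main}
There is an algorithm that maps a Turing machine $\cM$ to two channels $W,V:\cX\to\mathcal Y$ with rational transition probabilities and to a rational $\gamma>0$, with the following properties. Let $\bar P_S$ be uniform on $\cX$. Then $I(S;\widehat S)$ is strictly below the capacity of $W$, and:
\begin{enumerate}
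\item[(i)] If $\cM$ halts, there are an integer $n_0$, a bijection $f$ of $\cX^{n_0}$ and a stochastic map $g$ such that
\[
g\circ W^{\otimes n_0}\circ f=V^{\otimes n_0}.
\]
\item[(ii)] If $\cM$ does not halt, then for every sequence of $(n,m,R_0)$ codes with $n\to\infty$, $m\le(1+\gamma)n$ and $R_0\le\gamma$, the error has positive limit inferior.
\end{enumerate}
\end{teo}

\begin{cor}\label{cor:unc}
Fix any $L\ge1$. No algorithm computes $R_0^*$, $\alpha^*$ or $\alpha^*_{\rm s}$ to within $L$ on all rational instances for which the quantity is finite. It is undecidable whether $R_0^*=0$ or $L\le R_0^*<\infty$, given that one of the two holds.
\end{cor}

Applied to blocks of $j$ letters, and with closed constraints, the hybrid bound of \cite{hadd} is
\begin{equation}\label{eq:hyb}
R_0^{(j)}=\tfrac1j\min\big[I(U;S^j\widehat S^j)-I(U;Y^j)\big]^+ .
\end{equation}
The minimum is over the laws $\bar P_S^{\otimes j}P_{UX^j|S^j}W^{\otimes j}P_{\widehat S^j|UY^j}$ that have marginal $\bar P^{\otimes j}_{S\widehat S}$ and satisfy $I(U;S^j)\le I(U;Y^j)$.

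\begin{cor}\label{cor:letter}
No algorithm produces, for every rational instance, a sequence of lower bounds converging to $R_0^*$. Hence $R_0^*$ is not a minimum of information measures, under finitely many closed information constraints, over auxiliary variables of computably bounded size. For every $j$ there is an instance with $R_0^*=0<R_0^{(j)}$.
\end{cor}

\begin{cor}\label{cor:berg}
There are a source $\bar P_{XY}$ with zero G\'acs--K\"orner common information and a target $\bar P_{S\widehat S}$ such that local operations turn $\bar P_{XY}^{\otimes n}$ exactly into $\bar P_{S\widehat S}^{\otimes n}$ for all large $n$, but not for $n=1$. Thus \cite[Conjecture 1]{berg} is false.
\end{cor}

\begin{oss}
Part (i) is exact and holds for every input sequence, while part (ii) excludes approximate simulation of a random input. The theorem therefore covers the exact, worst-case and average-case models of \cite{hadd} at once. In both parts, empirical coordination of $(S,\widehat S)$ is achievable by separate source and channel coding.
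\end{oss}

\begin{oss}
In part (i) the signals $(X^{n_0},Y^{n_0})$ are exactly i.i.d., so the theorem still holds if the signals, viewed on their own, must look i.i.d. Coordinating all four sequences jointly, as in \cite{cervia}, is a stronger requirement about which we make no claim. Our alphabets grow with $\cM$, so formulas for particular channels are not excluded.
\end{oss}

\section{Proof of Theorem \ref{teo:main}: construction and achievability}\label{sec:ach}
Both channels will reveal some bits of their input, and they differ only in the law of the erasure pattern. We first encode the test in these two laws. We then attach the bits to lines in a finite plane, which prevents the encoder from coding over them.

\subsection{Erasure patterns}
Take $(\cA,\cD,\lambda)$ from Lemma~\ref{lem:test} and put $k=|\cA|\ge3$. We call the elements of $\cA$ \emph{colors} and those of $\mathbb Z_k$ \emph{labels}. We define a finite set $\cB$ of \emph{slots}, each with a color $\chi(\beta)$, and a partition of $\cB$ into \emph{bundles}, each with a \emph{demand} in $(0,1)$. For each label $\ell$ we also define a law $\mu_\ell$ on subsets of $\cB$; the slots in the subset are called \emph{open}. The slots come in disjoint gadgets of three types, and distinct gadgets are independent under every $\mu_\ell$.

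\begin{enumerate}
\item For each generator $s$ and each $a\in\cA$ with $sa\in\cA$, there are four slots $\beta_1,\beta_2,\beta_3,\beta_4$ of colors $a,sa,e,s$. They form the bundles $\{\beta_1,\beta_2\}$ and $\{\beta_3,\beta_4\}$, each of demand $1/4$. Under every $\mu_\ell$, the slots $\beta_1,\beta_3$ are both open with probability $1/2$ and both closed otherwise. Independently of this, each of $\beta_2,\beta_4$ is open with probability $1/2$, and both are open with probability $1/8$.

\item For each $a\in\cA\setminus\{e\}$ and each label $l$, there is a bundle of two slots, of colors $e$ and $a$, with demand $1/128$. Under $\mu_l$ they are both open with probability $1/16$ and both closed otherwise. Under $\mu_\ell$ with $\ell\ne l$ they are open independently with probability $1/2$.

\item For each map $c:\cA\to\mathbb Z_k$ with $\{a:c(a)=c(e)\}\notin\cD$, there is a bundle of $k$ slots, one of each color, with demand $2\cdot4^{-k}$. Under $\mu_\ell$ they are independent. The slot of color $a$ is open with probability $1/4$ if $\ell=c(a)$, and with probability $1/2$ otherwise.
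\end{enumerate}

Let $\nu$ be the law under which the bundles are independent, each being entirely open with probability equal to its demand and entirely closed otherwise.

For block length $n$, let $\cC=[1,n]\times\mathbb Z_k$. Its elements are \emph{cells}, and the label of a cell is its second coordinate. We define two laws $\mu^{(n)}$ and $\nu^{(n)}$ on subsets of $\cC\times\cB$, both independent across cells. The first uses $\mu_\ell$ in the cells of label $\ell$, and the second uses $\nu$ in all cells. A \emph{placed bundle} is a set $\{t\}\times\Delta$, with $t$ a cell and $\Delta$ a bundle.

A \emph{wiring} is a family $\phi=(\phi_a)_{a\in\cA}$ of permutations of $\cC$. For $E\subseteq\cC\times\cB$ put
\[
E^\phi=\{(t,\beta):(\phi_{\chi(\beta)}(t),\beta)\in E\},
\]
so that $|E^\phi|=|E|$. The following lemma is proved in the Appendix.

\begin{lem}\label{lem:wire}
Let $\theta=4^{-k-1}$ and $n_1=\lceil\lambda n/|\cB|\rceil$.
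\begin{enumerate}
\item[(i)] If $\cM$ halts, then for some $n$ there are a wiring $\phi$ and a coupling of $E\sim\mu^{(n)}$ with $F\sim\nu^{(n)}$ such that $F\subseteq E^\phi$.
\item[(ii)] If $\cM$ does not halt, then for every $n$ and $\phi$ there are pairwise disjoint unions of placed bundles $\Gamma_1,\dots,\Gamma_{n_1}$ such that, for every $u$,
\[
\mu^{(n)}\{E:\Gamma_u\subseteq E^\phi\}\le\nu^{(n)}\{F:\Gamma_u\subseteq F\}-\theta .
\]
\end{enumerate}
\end{lem}

\subsection{The two channels}
A \emph{tag} of color $a$ assigns a bit to each slot of color $a$. Number all pairs (color, tag of that color) from $1$ to $r$. Let $b$ be an integer with $b^2\ge4r+2$, to be fixed in Section~\ref{sec:conv}. Put
\[
w=b^3,\qquad q=2^w,
\]
and choose disjoint sets $T_1,\dots,T_{2r}\subseteq\mathbb F_q$ with $|T_\rho|=2^{w-\rho b}$.

A \emph{line} is an affine function on $\mathbb F_q$, identified with its graph. It has \emph{rank} $\rho$ if its slope lies in $T_\rho$. A \emph{port} is an ordered pair of lines of ranks $\rho$ and $2r+1-\rho$, for some $\rho\le r$. Its color and tag are those numbered $\rho$. A letter of $\cX$ consists of one port of color $a$ for each $(\ell,a)\in\mathbb Z_k\times\cA$.

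A word of $\cX^n$ thus has a port of color $a$ at each position $(t,a)\in\cC\times\cA$. It consists of $N=2k^2n$ lines. It determines $N_0=kn|\cB|$ \emph{tag bits}, indexed by $\cC\times\cB$. The ranks of its lines always sum to $N(r+\frac12)$. Therefore each value of the tag bits is compatible with exactly $2^\Lambda$ choices of slopes, where
\[
\Lambda=Nw-Nb\,(r+\tfrac12),
\]
and with all $2^{Nw}$ choices of intercepts. In a uniform word, the tag bits and the intercepts are independent and uniform.

On input $x\in\cX$, the channel $W$ outputs:
\begin{itemize}
\item an independent uniform point on each line of $x$;
\item an independent pattern $E\sim\mu^{(1)}$, together with the tag bits of $x$ indexed by $E$.
\end{itemize}
The channel $V$ is the same, with $F\sim\nu^{(1)}$ in place of $E$.

For a uniform input, the mutual informations across $W$ and $V$ are $2k^2w+\E|E|$ and $2k^2w+\E|F|$. Every slot is more likely to be open under each $\mu_\ell$ than under $\nu$. Hence $I(S;\widehat S)$ is strictly below the capacity of $W$.

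\subsection{The code when $\cM$ halts}
Take $n_0=n$, $\phi$ and the coupling from Lemma~\ref{lem:wire}(i). The encoder moves the source port at $(t,a)$ to position $(\phi_a(t),a)$, which is a bijection of $\cX^{n_0}$. The decoder undoes this permutation on the output. It now holds an independent uniform point on each source line, and the source tag bits indexed by $E^\phi$. It draws $F$ given $E$ according to the coupling and keeps only the bits indexed by $F$. For every source word, the result is distributed as the output of $V^{\otimes n_0}$. \done

\section{Proof of Theorem \ref{teo:main}: converse}\label{sec:conv}
We prove a statement in which $C$ may depend on the source and $S^n$ need not be exactly uniform.

\begin{prop}\label{prop:conv}
One can compute $b$ from the test and $\lambda$ so that the following holds when $\cM$ does not halt. There is no sequence of laws
\[
P_{S^nCX^n}\,W^{\otimes n}\,P_{\widehat S^n|Y^nC},\qquad n\to\infty,
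\]
with $H(C)\le n/b$ and $\tv(P_{S^n\widehat S^n},\bar P^{\otimes n}_{S\widehat S})\to0$.
\end{prop}

Part (ii) of the theorem follows with $\gamma=1/(b(1+\log|\cX|))$, which is rational because $|\cX|$ is a power of two. Indeed, we may assume $m\ge n$, append the inputs $X_{n+1},\dots,X_m$ to $C$, and let the decoder simulate those channel uses.

Suppose that such a sequence exists. Below, the constants in $O(\cdot)$ can be computed from $k$ and $|\cB|$. They do not depend on $b$, on $n$ or on the sequence. Terms $o(n)$ refer to $n\to\infty$ with $b$ fixed, and are absorbed into the $O(\cdot)$ terms for large $n$. We drop the superscript $n$, and the subscripts $i,j\in[1,N]$ now index \emph{lines}.

The output $Y$ consists of points $M_j=(J_j,X_j(J_j))$, a pattern $E$, and the tag bits of $X$ on $E$. Let $Z$ consist of $C$, $E$ and these bits. Then $(M,Z)$ is equivalent to $(Y,C)$, and $H(Z)=O(n)$. We write the decoder as a function of its \emph{view} $\Xi=(Y,C,\Omega)$, where $\Omega$ is a private seed, and we put $J_0=(E,\Omega)$. The variables $J_0,\dots,J_N$ are independent of each other and of $(S,C,X)$.

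The action $\widehat S$ consists of points $Q_i$, a pattern $F$, and bits indexed by $F$. We may assume that $F$ is a union of placed bundles, because deleting incomplete bundles preserves the target law and so cannot increase the error. Call $\widehat S$ \emph{valid} if every $Q_i$ lies on $S_i$ and the announced bits agree with the tag bits of $S$. This event has probability $1-o(1)$. We will bound entropies by counting possibilities on this event; its complement contributes $o(n)$, as in Fano's inequality.

By Remark~\ref{oss:facts},
\begin{gather}
H(S)=Nw+\Lambda+N_0+o(n)\ge2Nw-O(bn),\label{eq:HS}\\
H(Q|S)=Nw+o(n),\qquad I(Q;S)=Nw+o(n),\qquad I(F;S)=o(n).\label{eq:target}
\end{gather}
Moreover,
\begin{equation}\label{eq:cap}
I(S,C,X;Y,C)\le H(Y|J_1,\dots,J_N,E)+H(C)\le Nw+\E|E|+n/b .
\end{equation}

\subsection{Each announced point depends on one received point}
For $A\subseteq[1,N]$, run the system a second time. Keep $(S,C,X)$ and $(J_j)_{j\in A}$, and redraw the other $J_j$, including $J_0$. Denote the results by $M^A,Z^A,Q^A$, and let
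\[
I_A=\{i:Q_i=Q^A_i\}.
\]
The abscissae in $(M,M^A)$ are independent of $S$, and given them, $(M,M^A)$ is described by $2N-|A|$ field elements. On the other hand, two distinct points determine a line, and one point leaves at most $q$ lines. Hence
\begin{equation}\label{eq:two}
H(S)-(2N-|A|)w-O(n)\le H(S|M,M^A,Z,Z^A)\le H(S|Q,Q^A)\le w\,\E|I_A|+o(n).
\end{equation}
With \eqref{eq:HS} and $w=b^3$, this gives
\begin{equation}\label{eq:low}
\E|I_A|\ge|A|-O(n/b^2).
\end{equation}

Next, $Q$ and $Q^\emptyset$ are independent given $(S,C,X)$. By \eqref{eq:target} and \eqref{eq:cap},
\[
I(Q;Q^\emptyset|S)\le I(Q;S,C,X)-I(Q;S)=O(n).
\]
Given $(S,Q^\emptyset)$, we can describe $Q$ by the set $I_\emptyset$ and by the abscissae outside it. Therefore
\[
Nw-O(n)\le H(Q|S,Q^\emptyset)\le N+w(N-\E|I_\emptyset|)+o(n),
\]
that is,
\begin{equation}\label{eq:empty}
\E|I_\emptyset|=O(n/w).
\end{equation}

For each value of $(C,X)$, the point $Q_i$ is a function of $J_0,\dots,J_N$. Lemma~\ref{lem:dict} yields a number $\delta_i$ and an index $\pi(i)\in[1,N]$, both functions of $(C,X)$. Averaging \eqref{eq:low} over $A$ and using \eqref{eq:empty}, we find $\sum_i\E\delta_i=O(n/b^2)$. By the Cauchy--Schwarz inequality,
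\begin{equation}\label{eq:sqrt}
\sum_i\E\sqrt{\delta_i}=O(n/b).
\end{equation}
In particular, for every $A\subseteq[1,N]$,
\begin{equation}\label{eq:sym}
\E\,|I_A\,\triangle\,\pi^{-1}(A)|=O(n/b).
\end{equation}

\subsection{The decoder can estimate $\pi$}
Let $\widetilde X$ be drawn from the conditional law of $X$ given $\Xi$, using fresh randomness. Let $\widetilde\pi$ be the map associated with $(C,\widetilde X)$. We claim that
\begin{equation}\label{eq:know}
\E\,|\{i:\pi(i)\ne\widetilde\pi(i)\}|=O(n/b).
\end{equation}

By \eqref{eq:two} and \eqref{eq:empty}, $H(S|M,M^\emptyset)=O(n)$. The $2N$ abscissae are uniform and independent of $S$, so
\[
H(M,M^\emptyset)\ge2Nw+I(S;M,M^\emptyset)\ge4Nw-O(bn).
\]
Fix $A$, and realize $M^A$ as $(M_A,M^\emptyset_{A^c})$. Each point has entropy at most $2w$, so
\[
I(M;M^A|M_A)\le2w|A^c|-H(M^\emptyset_{A^c}|M)\le4Nw-H(M,M^\emptyset)=O(bn).
\]
The two runs use independent seeds, and $Z,Z^A$ have entropy $O(n)$. Data processing therefore gives $I(Q;Q^A|M_A)=O(bn)$.

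Put $G=(I_A,Q_{I_A})$. Given either $Q$ or $Q^A$, this variable is determined by the set $I_A$, which takes $N$ bits. So \eqref{eq:common} gives
\[
H(G|M_A)=O(bn).
\]
Now extend the draw of $\widetilde X$ to a draw of $(\widetilde X,\widetilde I_A)$ from the conditional law of $(X,I_A)$ given $\Xi$, and put $\widetilde G=(\widetilde I_A,Q_{\widetilde I_A})$. Since $Q$, $M_A$ and $C$ are functions of $\Xi$, we also have $H(\widetilde G|M_A)=O(bn)$, and \eqref{eq:sym} holds for $(\widetilde I_A,\widetilde\pi)$. The pair $(G,\widetilde G)$ supplies a point on $S_i$ for each $i\in I_A\cup\widetilde I_A$. Hence
\[
H(S)-w|A|\le H(S|M_A)\le O(bn)+H(S|G,\widetilde G)\le O(bn)+2Nw-w\,\E|I_A\cup\widetilde I_A| .
\]
By \eqref{eq:HS} and \eqref{eq:sym},
\[
\E\,|\pi^{-1}(A)\cup\widetilde\pi^{-1}(A)|\le|A|+O(n/b).
\]
The law of $(\pi,\widetilde\pi)$ does not depend on $A$. Averaged over all $A\subseteq[1,N]$, the left side equals $N/2+\frac14\E|\{i:\pi(i)\ne\widetilde\pi(i)\}|$, and $|A|$ averages to $N/2$. This proves \eqref{eq:know}.

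\subsection{The map $\pi$ is close to a wiring}
Let $J'_1,\dots,J'_N$ be fresh uniform field elements, and put $\Theta=(\Xi,\widetilde X,J')$. Then $(S,X)-(Y,C)-\Theta$ is a Markov chain, and $\Theta$ determines $\widehat S$ and $\widetilde\pi$.

For each $i$, we use $\Theta$ to define a map $\psi_i$ on lines. Given a line $x$, put $j=\widetilde\pi(i)$, replace $M_j$ by $(J'_j,x(J'_j))$ in the view, and run the decoder to obtain a point $Q'_i$. Let $\psi_i(x)$ be the line through $Q_i$ and $Q'_i$ if there is exactly one, and an arbitrary fixed line otherwise.

If $\widetilde\pi(i)=\pi(i)$ and $x=X_{\pi(i)}$, this is the run in which only $J_{\pi(i)}$ is redrawn. As $\pi(i)$ depends only on $(C,X)$, that run has the same joint law with $S$ as the original one, so it is valid with probability $1-o(1)$. By Lemma~\ref{lem:dict}, it leaves $Q_i$ unchanged with probability at most $22\,\E\sqrt{\delta_i}$. By \eqref{eq:sqrt} and \eqref{eq:know}, the set
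\[
\cG_1=\{i:\widetilde\pi(i)=\pi(i)\text{ and }S_i=\psi_i(X_{\pi(i)})\}
\]
satisfies $\E|\cG_1^c|=O(n/b)$.

Let $\cG_2$ be the set of $i\in\cG_1$ such that no other element of $\cG_1$ has image $\pi(i)$, and $\rk X_{\pi(i)}\le\rk S_i$. Suppose that we are told $\Theta$, and in addition the set $\cG_1$ and all ranks in $S$ and $X$. The additional information has entropy $O(n)$. We count the possibilities for $S$.

A line of rank $\rho$ through a known point has $2^{w-\rho b}$ possibilities. Using the points $Q_i$ thus leaves at most $2^\Lambda$ possibilities for $S$. For any $j$, however, the lines $S_i$ with $i\in\cG_1$ and $\pi(i)=j$ can all be recovered from $X_j$, which passes through the known point $M_j$.
\begin{itemize}
\item If there are $u\ge2$ such lines, describing $X_j$ instead saves at least $u(w-2rb)-w\ge u(w/2-2rb)\ge ub$ bits.
\item If there is one, and $\rk X_j>\rk S_i$, it saves at least $b$ bits.
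\end{itemize}
Combining this count with \eqref{eq:HS} and \eqref{eq:cap},
\[
\Lambda-O(n)\le H(S|Y,C)=H(S|\Theta)\le\Lambda-b\,\E|\cG_1\setminus\cG_2|+O(n).
\]
Hence $\E|\cG_2^c|=O(n/b)$.

The map $\pi$ is injective on $\cG_2$, and $S$ and $X$ have the same total rank. Therefore
\[
\sum_{i\in\cG_2}\big(\rk S_i-\rk X_{\pi(i)}\big)\le\sum_{j\notin\pi(\cG_2)}\rk X_j\le2r|\cG_2^c| .
\]
The terms on the left are nonnegative integers, so at most $2r|\cG_2^c|$ of them are nonzero. Also, at most $|\cG_2^c|$ elements of $\cG_2$ share their image with an index outside $\cG_2$. Consequently the set
\[
\cG=\{i\in\cG_2:\ \rk X_{\pi(i)}=\rk S_i,\ \ \pi^{-1}(\pi(i))=\{i\}\}
\]
satisfies $\E|\cG^c|=O(n/b)$.

We now define a wiring. Set $\phi_a(t)=v$ if $\pi$ maps the first line of the port at $(t,a)$, and no other line, to the first line of the port at $(v,a)$. This partial map is injective, and we extend it to a permutation by a fixed rule. The wiring $\phi$ is a function of $(C,X)$, so \emph{it is independent of $E$}.

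Call a source port \emph{good} if its first line is indexed by $\cG$. A line of rank at most $r$ is the first line of its port, and the rank identifies the color and the tag. So a good source port at $(t,a)$ has the same tag as the input port at $(\phi_a(t),a)$, and $\phi_a(t)$ can be read from $\widetilde\pi$.

\subsection{No capacity is left over}
Put $\varepsilon=(\log b)/b$. By concavity of the binary entropy function, $H(\cG)=O(\varepsilon n)$. Given $\Theta$ and $\cG$, we know the tag bits of $S$ indexed by $F$. We also know those indexed by $E^\phi$ that belong to good ports. Once all tag bits are given, the points $Q_i$ leave at most $2^\Lambda$ possibilities for $S$. Hence
\[
H(S|Y,C)=H(S|\Theta)\le\Lambda+N_0-\E|F\cup E^\phi|+O(\varepsilon n).
\]
By \eqref{eq:HS} and $|E^\phi|=|E|$,
\[
I(S;Y,C)\ge Nw+\E|E|+\E|F\setminus E^\phi|-O(\varepsilon n).
\]
Subtracting this from \eqref{eq:cap} gives
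\begin{equation}\label{eq:tight}
I(C,X;Y,C|S)+\E|F\setminus E^\phi|=O(\varepsilon n).
\end{equation}
Thus the excess capacity of $W$ is spent on source bits that the decoder discards, and it cannot supply common randomness. By \eqref{eq:target} and \eqref{eq:tight},
\[
I(F;\phi)\le I(F;S)+I(F;C,X|S)=O(\varepsilon n).
\]
The law $P_F$ is at distance $o(1)$ from $\nu^{(n)}$. It is supported on unions of placed bundles, where $-\log\nu^{(n)}=O(n)$. With Remark~\ref{oss:facts}, this implies $D(P_F\|\nu^{(n)})=o(n)$. Therefore
\begin{equation}\label{eq:div}
D(P_{\phi F}\,\|\,P_\phi\otimes\nu^{(n)})=I(F;\phi)+D(P_F\|\nu^{(n)})=O(\varepsilon n).
\end{equation}

\subsection{Choice of $b$}
For each value of $\phi$, fix sets $\Gamma_1,\dots,\Gamma_{n_1}$ as in Lemma~\ref{lem:wire}(ii). Let $\nu_u$ be the probability under $\nu^{(n)}$ that all of $\Gamma_u$ is open, and put
\[
\Phi=\sum_{u=1}^{n_1}\big(\nu_u-\mathds 1\{\Gamma_u\subseteq F\}\big).
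\]
The sets $\Gamma_u$ are disjoint, so at most $|F\setminus E^\phi|$ of them are contained in $F$ but not in $E^\phi$. Since $E$ is independent of $\phi$, Lemma~\ref{lem:wire}(ii) and \eqref{eq:tight} give
\[
\E\Phi\ge\theta n_1-O(\varepsilon n).
\]
Under $P_\phi\otimes\nu^{(n)}$, and given $\phi$, the terms of $\Phi$ are independent and centered, and each lies in an interval of length one. Hoeffding's lemma bounds the natural logarithm of the mean of $\exp(\theta\Phi)$ under this law by $\theta^2n_1/8$. The variational formula for divergence \cite{blm} and \eqref{eq:div} then give
\[
\theta\,\E\Phi\le\theta^2n_1/8+O(\varepsilon n).
\]
The last two displays imply
\[
\frac{7\theta^2\lambda}{8|\cB|}\le c_0\,\frac{\log b}{b},
\]
where $c_0$ can be computed from $k$ and $|\cB|$. We choose $b$ to be the least positive integer with $b^2\ge4r+2$ for which this inequality fails. The assumed sequence then cannot exist. \done

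\appendix
\subsection{Proof of Lemma \ref{lem:dict}}
Represent each value of $\kappa$ by a distinct standard basis vector, and take the orthogonal (Efron--Stein) decomposition of the resulting vector-valued function \cite[Section 8.3]{od}. The squared norms $\omega_B$ of its components, indexed by $B\subseteq[0,N]$, satisfy
\[
\omega_B\ge0,\qquad\sum_B\omega_B=1,\qquad p(A)=\sum_{B\subseteq A}\omega_B .
\]
Write $\omega_j=\omega_{\{j\}}$, $\omega(A)=\sum_{j\in A}\omega_j$ and $d=1-\omega([1,N])$. The average of $p(A)$ over $A\subseteq[1,N]$ is at most $\omega_\emptyset+\frac12(1-d)+\frac14(d-\omega_\emptyset)$. This gives $0\le d\le\delta$. We have $p(A)\ge\omega_j$ if $j\in A$, and $p(A)\le1-\omega_j$ if $j\notin A$. It therefore suffices to find $j\ge1$ with $\omega_j\ge1-22\sqrt d$.

Fix $A\subseteq[1,N]$ and put $A'=[1,N]\setminus A$. Call $J_A$ the row, and call the remaining variables, including $J_0$, the column. Given all the variables, let $\xi$ be the probability that redrawing the column preserves $\kappa$. Let $\eta$ be the same probability for the row. Then $\E\xi\ge\omega(A)$ and $\E\eta\ge\omega(A')$, so $\E\xi+\E\eta\ge1-d$.

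The configuration with a redrawn column and the one with a redrawn row are independent. Hence $\E\xi\eta\le p(\emptyset)\le d$, and
\[
\E\,\xi(1-\xi)\le\E\big[\xi\eta+(1-\xi)(1-\eta)\big]\le3d .
\]
Let $\varrho$ be the conditional law of $\kappa$ given the row. Then $\xi=\varrho(\kappa)$, and its mean given the row is $\bar\xi=\sum_z\varrho(z)^2$. The mean of $\xi^2$ given the row is
\[
\sum_z\varrho(z)^3\le\bar\xi^{\,3/2}\le\tfrac12(\bar\xi+\bar\xi^{\,2}).
\]
It follows that $\E(\xi-\bar\xi)^2=\E\xi^2-\E\bar\xi^{\,2}\le\E\xi-\E\xi^2\le3d$. The same holds for $\eta$ and its mean $\bar\eta$ given the column. Since $\bar\xi$ and $\bar\eta$ are independent,
\[
\omega(A)\,\omega(A')\le\E\,\bar\xi\bar\eta\le\E\,\xi\eta+2\sqrt{3d}\le5\sqrt d .
\]
Averaging over $A$ gives $(1-d)^2-\sum_{j\ge1}\omega_j^2\le20\sqrt d$. Thus $\max_{j\ge1}\omega_j\ge\sum_{j\ge1}\omega_j^2\ge1-22\sqrt d$. \done

\subsection{Proof of Lemma \ref{lem:wire}}
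Fix a wiring and a gadget. For a gadget of type 2 or 3, let $\Gamma(t)$ be its bundle placed at the cell $t$. For type 1, put $t'=\phi_s^{-1}\phi_{sa}(t)$ and
\[
\Gamma(t)=\{(t,\beta_1),(t,\beta_2),(t',\beta_3),(t',\beta_4)\}.
\]
In each case the sets $\Gamma(t)$, $t\in\cC$, partition the placed slots of the gadget. The table defines when $t$ \emph{violates} the gadget. It also lists the probability of $\Gamma(t)\subseteq F$ under $\nu^{(n)}$, and the probability of $\Gamma(t)\subseteq E^\phi$ under $\mu^{(n)}$ when there is a violation.
\[
\begin{array}{c|l|c|c}
\text{type}&\text{violation}&\Gamma(t)\subseteq F&\Gamma(t)\subseteq E^\phi\\ \hline
1&\phi_{sa}(t)\ne\phi_s\phi_e^{-1}\phi_a(t)&1/16&1/32\\
2&\phi_e(t)\ne\phi_a(t)\text{, and both have label }l&1/128&1/256\\
3&\phi_a(t)\text{ has label }c(a)\text{ for all }a&2\cdot4^{-k}&4^{-k}
\end{array}
\]
For type 1, note that $E^\phi$ reads $(t,\beta_2)$ and $(t',\beta_4)$ from the same cell. It reads $(t,\beta_1)$ and $(t',\beta_3)$ from the cells $\phi_a(t)$ and $\phi_e(t')$, which coincide exactly when there is no violation. The probability is thus $\frac18\cdot\frac14$ with a violation and $\frac18\cdot\frac12$ without. In every row, the two entries differ by at least $\theta$.

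\emph{Part (ii).} Define an action on $\cC$ by $\sigma(s)=\phi_s\phi_e^{-1}$ for each generator $s$. Suppose that $t$ violates no gadget, and let $v=\phi_e(t)$. The gadgets of type 1 give $\phi_a(t)=\sigma(a)v$ for all $a\in\cA$, by induction on the length of $a$. Those of type 2 show that $\sigma(a)v=v$ exactly when $\phi_a(t)$ and $\phi_e(t)$ have the same label. Those of type 3 show that the set of such $a$ belongs to $\cD$. So $v$ passes.

By Lemma~\ref{lem:test}, at least $\lambda kn$ cells violate some gadget. There are at most $|\cB|$ gadgets, so one of them is violated by at least $n_1$ cells. The corresponding sets $\Gamma(t)$ have the required properties.

\emph{Part (i).} Let $\sigma$ be an action on $[1,n]$ in which every point passes. Join $v$ to $\sigma(a)v$ whenever $a\in\cA$ and the two points differ. Since $\cA$ is symmetric, this graph has degree at most $k-1$, and so it has a proper labeling $z:[1,n]\to\mathbb Z_k$. Put
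\[
\phi_a(v,\ell)=\big(\sigma(a)v,\ \ell+z(\sigma(a)v)-z(v)\big).
\]
This formula defines a group action on $\cC$, so there is no violation of type 1. The cell $\phi_a(v,\ell)$ has label $\ell$ exactly when $\sigma(a)v=v$, and then it equals $(v,\ell)$. This excludes violations of type 2 and, because $v$ passes, those of type 3.

We split the placed bundles into clusters that are independent both for $E^\phi$ and for $F$, and couple each cluster separately.

For type 1, the clusters are the sets $\Gamma(t)$. Each of the two bundles in $\Gamma(t)$ lies in $E^\phi$ with probability $1/4$, and both do with probability $1/16$. We let $F$ contain exactly those that do.

For type 2, each placed bundle reads from at most one cell of label $l$. We pair two placed bundles if they read from the same such cell, and leave the others single. A single bundle lies in $E^\phi$ with probability $1/16$ or $1/4$. A pair does so with probability $\frac1{16}\cdot\frac12\cdot\frac12=\frac2{128}$. For type 3, each placed bundle is a cluster, and it lies in $E^\phi$ with probability at least $2\cdot4^{-k}$.

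So for types 2 and 3, the probability that a cluster lies in $E^\phi$ is at least the sum of its demands, which bounds the probability that $F$ meets it. We can therefore couple so that $F$ meets the cluster only when the whole cluster lies in $E^\phi$. \done

\subsection{Proof of the corollaries}
Take $W,V,\gamma$ from Theorem~\ref{teo:main}. Both parts of the theorem also hold for conversion of the source $\bar P_XW$, with $\bar P_X$ uniform. In part (i), the first node outputs $f^{-1}(X^{n_0})$. In part (ii), apply Proposition~\ref{prop:conv} with $C=(X_{n+1},\dots,X_m)$.

\emph{Corollary~\ref{cor:unc}.} Choose an integer $K\ge2L/\gamma$, and consider the channel $W^{\otimes(K+1)}$ with the target $(\bar P_SV)^{\otimes K}$. The capacity exceeds the mutual information of the target, so $R_0^*<\infty$ by \cite{cuff} and channel coding. If $\cM$ halts and $n\ge n_0$, some multiple of $n_0$ lies between $Kn$ and $(K+1)n$. Padding the source with dummy letters then gives an exact code, so $R_0^*=0$. If $\cM$ does not halt, part (ii) gives $R_0^*\ge K\gamma\ge L$.

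For the conversion rates, take $K$ copies of the resource and one copy of the target. The rate is at least $K$ if $\cM$ halts, and at most $K/(1+\gamma)$ otherwise. All three gaps can be made arbitrarily large by increasing $K$. An approximation to within a fixed constant would therefore decide the halting problem.

\emph{Corollary~\ref{cor:letter}.} On the first instance above, convergent lower bounds on $R_0^*$ would eventually be positive exactly when $\cM$ does not halt. This is impossible, since the non-halting machines are not recursively enumerable. A minimum of the stated kind does admit such bounds: search finer and finer grids, relaxing the objective and the constraints by their moduli of continuity, and use compactness.

By the support lemma \cite{ck}, $R_0^{(j)}$ is such a minimum. Suppose that $R_0^{(j)}=0$ on the same instance. Add one more copy of $W$ per letter, and append its independent uniform input to $U$. Then $I(U;Y^j)$ strictly exceeds $I(U;S^j\widehat S^j)$. The inner bound of \cite{hadd} now gives vanishing error with $K+2$ copies of $W$ and no common randomness. Since $K+2\le(1+\gamma)K$, the machine halts. Thus $R_0^{(j)}>0$ for every non-halting machine. The machines with $R_0^{(j)}>0$ are recursively enumerable, so they include one that halts. For that machine $R_0^*=0$.

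\emph{Corollary~\ref{cor:berg}.} With positive probability $E$ is empty. So two inputs of $W$ have a common output whenever their corresponding lines all have different slopes. Each $T_\rho$ has at least three elements, so any two inputs are related in this way to a third. Hence $\bar P_XW$ and its powers have zero G\'acs--K\"orner common information.

Consider the source $(\bar P_XW)^{\otimes(K+1)}$ and the target $(\bar P_SV)^{\otimes K}$. If $\cM$ halts, exact conversion is possible for all $n\ge n_0$. If not, it is impossible for $n=1$, since otherwise it would be possible for all $n$. Convertibility for $n=1$ is a finite system of polynomial equations and inequalities, which is decidable by Tarski's theorem. It must therefore fail for some halting machine. \done

\end{document}
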